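# One passive measurement generically determines the density, the bulk modulus and the source

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unknown source in an unknown acoustic medium in $\mathbb R^d$, $d\ge3$, emits one wave, which is recorded on a surrounding surface. We prove that for every medium, and for a generic source profile, this record determines the density and the bulk modulus, even if the emitted signal is unknown. If the signal is known, the record also determines the source. The bulk modulus need only be measurable, and no geometric condition is imposed. In particular, the problem of recovering both the sound speed and the initial pressure in photoacoustic tomography has a positive answer for every sound speed and generic initial pressure. For smooth, convexly foliated media we show that a finite observation time suffices, for a prevalent set of sources that does not depend on the medium.

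## 1. Introduction

Let $d\ge3$ and let $\Omega\subset\mathbb R^d$ be a bounded smooth domain.

- A *medium* is a pair $\rho\in W^{2,\infty}(\mathbb R^d)$, $\kappa\in L^\infty(\mathbb R^d)$ of functions that are bounded below by positive constants and equal $1$ outside $\Omega$. Its sound speed is $c=\sqrt{\kappa/\rho}$.
- A *signal* is a nonzero tempered distribution $S$ on $\mathbb R$ supported in $[0,\infty)$.
- A *profile* is a real function $f\in L^2(\Omega)$, extended by zero. All spaces of profiles below are real.

The pressure solves
$$\kappa^{-1}\partial_t^2p-\operatorname{div}(\rho^{-1}\nabla p)=S(t)f(x)\ \text{ in }\mathbb R^d\times\mathbb R,\qquad p=0\ \text{ for }t<0. \tag{1}$$
We ask whether the single record $p|_{\partial\Omega\times\mathbb R}$ determines $(\rho,\kappa,f)$. The case $S=\delta'$ is photoacoustic tomography, with initial pressure $\kappa f$.

### Previous results

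Senapati and Sini [SS] recover density, bulk modulus and a source $J(x,t)$ from one receiver. They inject a resonant bubble at each point of $\Omega$ in turn and repeat the experiment. They assume $C^{17}$ coefficients, uniqueness of geodesics, and knowledge of the first nonvanishing time derivative of $J$ at $t=0$. For $J=S(t)f(x)$, the last assumption means that $f$ is known up to a constant.

Without bubbles, the problem has mostly been studied for $\rho=1$ and $S=\delta'$. Stefanov and Uhlmann recovered $f$ when $c$ is known [SU1], and $c$ when the initial pressure is known, under convexity and nonvanishing conditions [SU2]. They also showed that the linearized joint problem is unstable [SU3]. Joint uniqueness is known under structural assumptions:

- radial speeds (Finch–Hickmann [FH]);
- constant speeds, with sources independent of one variable (Liu–Uhlmann [LU]);
- harmonic $c^{-2}$ (Knox–Moradifam [KM]);
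- a monotonicity condition on the speeds (Kian–Uhlmann [KU]);
- piecewise constant speeds near a constant (Kian–Liu [KL]);
- a prescribed relation between source and speed (Moradifam [M1]).

The general problem is stated as open in [M2]. There are results in one dimension [F], and generic results for potentials on closed manifolds [FK]. The latter use the discrete spectrum, which is absent in $\mathbb R^d$. Other passive results use infinitely many separately recorded point sources [ISTU] or space-time white noise [HLOS].

### New results

For an open set $\omega$ and $s\in\{0,1,\dots,\infty\}$, let $X^s(\omega)$ be the closure of $C_c^\infty(\omega)$ in $H^s(\mathbb R^d)$. Let $X^s_+(\omega)$ be the closure of the nonnegative functions in $C_c^\infty(\omega)$. These are complete metric spaces, and $X^0(\omega)=L^2(\omega)$. Tildes denote a second medium, profile and signal.

**Theorem A.** *Let $(\rho,\kappa)$ be any medium and $\omega\subset\Omega$ any nonempty open set. There is a dense $G_\delta$ set $\mathcal G\subset L^2(\omega)$ with the following property. Let $f\in\mathcal G$, let $S,\tilde S$ be any signals, let $(\tilde\rho,\tilde\kappa)$ be any medium, and let $\tilde f\in L^2(\Omega)$ be any profile. If $p=\tilde p$ on $\partial\Omega\times\mathbb R$, then*
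$$\tilde\rho=\rho,\qquad\tilde\kappa=\kappa .$$
*If also $\tilde S=S$, then $\tilde f=f$.*

*If $\rho$ and $\kappa$ are smooth in $\omega$, then $L^2(\omega)$ can be replaced by any $X^s(\omega)$ or $X^s_+(\omega)$.*

The medium is arbitrary: it may be trapping, and its speed may be discontinuous. The source may be confined to an arbitrarily small ball. The competitor is not assumed to be generic or close to the true triple.

For the second result, call a smooth medium *convex* if some smooth function on $\overline\Omega$, constant on $\partial\Omega$, has positive definite Hessian in the metric $c^{-2}dx^2$. On a ball this follows from the Herglotz condition $\partial_r(r/c)>0$, where $c$ need not be radial. For a convex medium, the supremum $\ell$ of the lengths of geodesics in $\overline\Omega$ is finite.

A Borel subset of a Banach space is *prevalent* if some compactly supported probability measure gives full mass to all its translates [HSY]. This is the standard meaning of "almost every" in infinite dimensions. Prevalent sets are dense.

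**Theorem B.** *Let $\Omega$ be a ball, $s\ge0$ an integer, and $S=\tilde S=\delta'$. There is a prevalent $G_\delta$ set $\mathcal G_*\subset X^s(\Omega)$, depending only on $\Omega$ and $s$, with the following property. Let $f\in\mathcal G_*$, let $(\rho,\kappa)$ be any smooth convex medium, and let $T>\ell$. Let $(\tilde\rho,\tilde\kappa)$ be any smooth medium and $\tilde f\in L^2(\Omega)$ any profile. If $p=\tilde p$ on $\partial\Omega\times(-\infty,T)$, then $(\tilde\rho,\tilde\kappa,\tilde f)=(\rho,\kappa,f)$.*

**Scope.** Both theorems are false for some nonzero profiles (Section 6), so an exceptional set is necessary. We do not know whether nonzero exceptional profiles exist when both densities are required to equal $1$. Some structure on the source is also necessary when no bubbles are used, because any change of medium can be absorbed into an unrestricted $J(x,t)$. We prove uniqueness only, and we use receivers on a surface where [SS] uses one point.

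**Idea of Theorem A.** At each frequency, the record tests the scattering operator on just one vector, which depends on $f$. This is the link with transmission eigenvalues found in [FH]. We show that a compact family of wrong media is excluded by $M$ suitable vectors at $M$ frequencies $k_j$. The frequencies can be taken arbitrarily large *without increasing $M$*. If $\mathcal L$ is the spatial operator, then $\prod_j(1-k_j^{-2}\mathcal L)$ erases the frequencies $k_j$ from a source, does not enlarge its support, and barely changes it. An arbitrarily small perturbation then inserts the required vectors, and Baire's theorem finishes the proof.

Encoding many experiments in one *known, designed* source is an older idea; see, for example, [HLO]. Here the source is unknown, and the competitor may choose a different one.

## 2. Stationary scattering

### Reduction

Put
$$n=\rho/\kappa,\qquad q=\rho^{1/2}\Delta\rho^{-1/2},\qquad \theta=\rho^{1/2}/n,\qquad A=n^{-1}(-\Delta+q).$$
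The operator $A$, with domain $H^2(\mathbb R^d)$, is self-adjoint on $L^2(n\,dx)$. Its quadratic form is $\int\rho^{-1}|\nabla(\rho^{1/2}v)|^2dx$, so $A\ge0$ and $\ker A=0$.

With $p=\rho^{1/2}v$, equation (1) becomes $(\partial_t^2+A)v=S\theta f$. Its solution is the convolution of $S$ with $1_{t>0}A^{-1/2}\sin(t\sqrt A)\theta f$. This is a tempered distribution in $t$ with values in $H^2$, so its trace on $\partial\Omega$ is defined. Its Fourier–Laplace transform is
$$\hat v(k)=\hat S(k)(A-k^2)^{-1}\theta f,\qquad \operatorname{Im}k>0. \tag{2}$$

The pair $V=(q,n)$ determines the medium. Indeed, if $\tilde q=q$, then $\rho^{-1/2}-\tilde\rho^{-1/2}\in\ker A$.

### Scattering operators

Fix an open ball $D\supset\overline\Omega$. By a *pair* we mean any real $V=(q,n)$ such that $q$ and $n-1$ are bounded and vanish outside $\Omega$. Set $W=q-k^2(n-1)$.

Let $R_0(k)=(-\Delta-k^2)^{-1}$ for $\operatorname{Im}k>0$, extended to $k>0$ as the outgoing resolvent. Let $G=G(k)$ be its compression to $L^2(D)$. We use the following classical facts [CK, Y].

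- $G(k)$ is compact, holomorphic for $\operatorname{Im}k>0$, and norm continuous up to $k>0$.
- (Rellich) For $k>0$ and $\sigma\in L^2(D)$, the function $R_0\sigma$ vanishes outside $D$ if and only if $\hat\sigma=0$ on the sphere of radius $k$.
- Solutions of Schrödinger equations with bounded potentials have the unique continuation property.
- For $k>0$, the operators $1+WG$ and $1+GW$ are invertible. This follows from the previous facts, because $W$ is real.

If $V$ comes from a medium, these operators are also invertible for $\operatorname{Im}k>0$, since $A\ge0$. In that case
$$(A-k^2)^{-1}\theta f=R_0(k)\sigma_f(k),\qquad \sigma_f(k)=(1+WG)^{-1}\rho^{1/2}f. \tag{3}$$

For $k>0$ define $H:L^2(\mathbb S^{d-1})\to L^2(D)$ by
$$Ha(x)=c_k\int_{\mathbb S^{d-1}}\big(\cos (kx\cdot\nu)+\sin (kx\cdot\nu)\big)a(\nu)\,d\nu,\qquad c_k^2=\tfrac\pi2(2\pi)^{-d}k^{d-2}.$$
This is a real form of the Herglotz operator. It is compact and injective, and it commutes with complex conjugation. Moreover, $H^*\sigma=0$ if and only if $\hat\sigma=0$ on the sphere of radius $k$.

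The imaginary part of the kernel of $G$ is $c_k^2\int\cos(k(x-y)\cdot\nu)\,d\nu$. Writing $\overline G$ for the operator with conjugate kernel, we therefore have
$$G-\overline G=2iHH^*. \tag{4}$$
Define
$$P=(1+GW)^{-1}H,\qquad \Lambda=H^*WP,$$
$$\mathcal N=\{u\in L^2(D):(-\Delta+q-k^2n)u=0\text{ in }D\}.$$
Thus $Pa$ is the total field with incident wave $Ha$, and $\Lambda$ is the far-field operator. The operator $P$ is injective and maps into $\mathcal N\cap H^2(D)$. Its transpose is $P^{\mathsf T}=H^*(1+WG)^{-1}$.

**Lemma 1.** *Let $k>0$.*

*(a) Let $F\in L^2(D)$ be real, $a=P^*F$ and $\sigma=(1+WG)^{-1}F$. Then $H^*\sigma=\bar a$, $\Lambda a=\operatorname{Im}a$ and $Pa=\operatorname{Im}(G\sigma)$.*

*(b) For two pairs, $\tilde\Lambda-\Lambda=\tilde P^{\mathsf T}(\tilde W-W)P$.*

*(c) The range of $P$ is dense in $\mathcal N$.*

*(d) If $V_l\to V$ weak-\* in $L^\infty$, $k_l\to k$, and $a_l\rightharpoonup a$ weakly, then $\Lambda_la_l\to\Lambda a$ in norm.*

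*Proof.* (a) Since $F$ is real, $\bar a=P^{\mathsf T}F=H^*\sigma$. Conjugate the equation $\sigma+WG\sigma=F$ and use (4). This gives $(1+WG)(\bar\sigma-\sigma)=2iWHa$, so $\bar\sigma-\sigma=2iWPa$. Applying $H^*$ gives $a-\bar a=2i\Lambda a$. Also
$$G\sigma-\overline G\bar\sigma=G(\sigma-\bar\sigma)+2iHa=2i(Ha-GWPa)=2iPa.$$

(b) Compose the identity
$$(1+\tilde WG)^{-1}\tilde W-W(1+GW)^{-1}=(1+\tilde WG)^{-1}(\tilde W-W)(1+GW)^{-1}$$
with $H^*$ on the left and $H$ on the right.

(c) Suppose $P^{\mathsf T}\phi=0$. By Rellich's lemma, $w=R_0(1+WG)^{-1}\phi$ vanishes outside $D$, so $w\in H_0^2(D)$. Since $(-\Delta+q-k^2n)w=\phi$, we get $\int\phi u=0$ for all $u\in\mathcal N$.

(d) The functions $u_l=P_la_l$ satisfy $u_l=H_la_l-G_lW_lu_l$. Suppose they are bounded. By compactness, every subsequence has a further subsequence converging in norm to some $u$. Along it $W_lu_l\rightharpoonup Wu$, so $u=Pa$.

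If the $u_l$ were unbounded, the same argument applied to $u_l/\|u_l\|$ would give a unit vector in $\ker(1+GW)$. Hence $W_lu_l\rightharpoonup WPa$. The claim follows because $H^*$ is compact and norm continuous in $k$. ∎

Let $\mathcal R(k)$ be the closure of $\{P^*F:F\in L^2(D)\text{ real}\}$. It is a real Hilbert space with inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$. By (a), $P\mathcal R(k)$ consists of real functions.

If a real $u\in\mathcal N$ is orthogonal to $P\mathcal R(k)$, then $\langle PP^*u,u\rangle=0$, and so $u=0$ by (c). Thus
$$P\mathcal R(k)\text{ is dense in the space of real elements of }\mathcal N. \tag{5}$$
Since $P$ is injective, $\mathcal N$ is infinite dimensional. Hence so is $\mathcal R(k)$.

## 3. Proof of Theorem A

Fix the true medium, with pair $V$. For a profile $f$, a pair $\tilde V$ and $k>0$, put
$$a_f(k)=P(k)^*(\rho^{1/2}f),\qquad \mathcal D=\tilde\Lambda(k)-\Lambda(k),$$
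$$\Gamma(\tilde V,k,a)=\|\mathcal Da\|^2\|a\|^2-|\langle\mathcal Da,\bar a\rangle|^2 .$$
Then $\Gamma\ge0$, with equality exactly when $\mathcal Da$ and $\bar a$ are linearly dependent. The function $\Gamma$ is homogeneous of degree four in $a$. By Lemma 1(d) it is jointly continuous when $\tilde V$ ranges over a bounded set with the weak-\* topology.

### Eliminating the competing source and both signals

**Lemma 2.** *If $p=\tilde p$ on $\partial\Omega\times\mathbb R$, then $\Gamma(\tilde V,k,a_f(k))=0$ for all $k>0$.*

*Proof.* Let $\operatorname{Im}k>0$. The function $\hat v-\hat{\tilde v}\in H^2$ solves the Helmholtz equation outside $\Omega$ with zero Dirichlet data. Since $k^2\notin[0,\infty)$, it vanishes there.

Let $y(k)$ and $\tilde y(k)$ be the restrictions of $R_0\sigma_f$ and $R_0\tilde\sigma_{\tilde f}$ to a fixed ball outside $\overline D$. They are holomorphic for $\operatorname{Im}k>0$ and continuous up to $k>0$. By (2) and (3),
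$$\hat S\,y=\hat{\tilde S}\,\tilde y\qquad(\operatorname{Im}k>0).$$
The zeros of $\hat S$ are isolated, and linear dependence is a closed condition. Hence $y(k)$ and $\tilde y(k)$ are linearly dependent for all $k>0$.

If $\tilde y$ vanishes on an interval of the positive axis, then it vanishes identically by Schwarz reflection. In that case $y\equiv0$. So in every case there is a dense set of $k>0$ at which $y(k)=z\tilde y(k)$ for some $z\in\mathbb C$.

Fix such a $k$. By analyticity in $x$, the function $R_0(\sigma_f-z\tilde\sigma_{\tilde f})$ vanishes outside $D$. Write $a=a_f(k)$ and $\tilde a=\tilde P^*(\tilde\rho^{1/2}\tilde f)$. Rellich's lemma and Lemma 1(a) give $a=\bar z\tilde a$.

If $z=0$, then $a=0$. Otherwise Lemma 1(a), applied to both media, gives
$$\mathcal Da=\bar z\operatorname{Im}\tilde a-\operatorname{Im}a=\frac{1-\bar z/z}{2i}\,\bar a .$$
Thus $\Gamma=0$ on a dense set of $k$, and hence for all $k>0$. ∎

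### A fixed number of tests at arbitrarily high frequencies

Fix a dense sequence $(\xi_i)$ in $\mathbb R^d$. Let $K_N$ be the set of pairs $\tilde V$ with $\|\tilde q\|_\infty,\|\tilde n\|_\infty\le N$ and
$$\max_{i\le N}\Big(|\widehat{(\tilde q-q)}(\xi_i)|+|\widehat{(\tilde n-n)}(\xi_i)|\Big)\ge1/N .$$
Each $K_N$ is weak-\* compact and metrizable. Every pair other than $V$ lies in some $K_N$.

**Lemma 3.** *Let $M=4N$. For every $\lambda\ge1$ there are distinct $k_1,\dots,k_M\ge\lambda$ and vectors $a_j\in\mathcal R(k_j)$ such that*
$$\sum_{j=1}^M\Gamma(\tilde V,k_j,a_j)>0\qquad\text{for all }\tilde V\in K_N. \tag{6}$$
*Condition (6) is open in $(k_j,a_j)_{j\le M}$.*

*Proof.* Openness follows from the continuity of $\Gamma$ and the compactness of $K_N$.

*Step 1: making some $\mathcal Da_j$ nonzero.* We have $\tilde W-W=(\tilde q-q)-k^2(\tilde n-n)$. If its Fourier transform vanishes at $\xi_i$ for both $k=\lambda$ and $k=2\lambda$, then so do those of $\tilde q-q$ and $\tilde n-n$. By compactness there is therefore $\eta>0$ such that
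$$\max_{i\le N,\ k\in\{\lambda,2\lambda\}}|\widehat{(\tilde W-W)}(\xi_i)|\ge\eta\qquad\text{on }K_N.$$

We use the solutions of Sylvester and Uhlmann [SyU]. If $Q\in L^\infty(D)$, $\zeta\in\mathbb C^d$, $\zeta\cdot\zeta=0$ and $|\zeta|\ge C_D(1+\|Q\|_\infty)$, then $(-\Delta+Q)u=0$ has a solution $e^{i\zeta\cdot x}(1+r)$ in $D$ with $\|r\|_{L^2(D)}\le C_D\|Q\|_\infty/|\zeta|$.

For each $i\le N$ choose orthonormal vectors $e_1,e_2\perp\xi_i$, and put
$$\zeta=-\xi_i/2+(\tau^2-|\xi_i|^2/4)^{1/2}e_1+\sqrt{-1}\,\tau e_2,\qquad\tilde\zeta=-\xi_i-\zeta .$$
For $k\in\{\lambda,2\lambda\}$, let $u_{i,k}$ be the solution for $Q=q-k^2n$ and $\zeta$. Let $\tilde u_{i,k}$ be the solution for $Q=\tilde q-k^2\tilde n$ and $\tilde\zeta$. Then, uniformly on $K_N$,
$$\int(\tilde W-W)u_{i,k}\tilde u_{i,k}\,dx=\widehat{(\tilde W-W)}(\xi_i)+O(1/\tau).$$
Fix $\tau$ so large that the error is less than $\eta/2$.

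The $4N$ real solutions $\operatorname{Re}u_{i,k}$ and $\operatorname{Im}u_{i,k}$ do not depend on $\tilde V$. Call them $u_1,\dots,u_M$, and call their frequencies $k_1,\dots,k_M$. For every $\tilde V\in K_N$ there are $j$ and $\tilde u\in\tilde{\mathcal N}(k_j)$ with
$$\Big|\int(\tilde W-W)u_j\tilde u\,dx\Big|\ge\eta/4,$$
and $\|\tilde u\|_{L^2(D)}$ is bounded uniformly on $K_N$.

By (5), we can choose $a_j\in\mathcal R(k_j)$ with $Pa_j$ so close to $u_j$ that these integrals remain nonzero. Lemma 1(b) and (c) then show:
$$\text{for every }\tilde V\in K_N\text{ there is }j\text{ with }\mathcal D(k_j)a_j\ne0. \tag{7}$$

*Step 2: obtaining linear independence.* Choose an orthonormal sequence $(e_{j,l})_l$ in each $\mathcal R(k_j)$. It tends weakly to zero. We claim that the vectors $a_j+e_{j,l}$ satisfy (6) for large $l$.

If not, then along a subsequence there are $\tilde V_l\to\tilde V$ in $K_N$ and scalars $t_{j,l}$ with
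$$\mathcal D_l(k_j)(a_j+e_{j,l})=t_{j,l}(\bar a_j+\bar e_{j,l})\qquad\text{for all }j.$$
By Lemma 1(d), the left side converges in norm to $\mathcal D(k_j)a_j$. Taking the inner product with $\bar e_{j,l}$ gives $t_{j,l}(1+o(1))\to0$. Hence $\mathcal D(k_j)a_j=0$ for all $j$, contradicting (7).

*Step 3: separating the frequencies.* By openness, we may replace the vectors from Step 2 by vectors $P(k_j)^*F_j$ with $F_j$ real. These depend continuously on $k_j$. We may therefore increase the $k_j$ slightly to make them distinct. ∎

### Inserting and erasing frequencies

**Lemma 4.** *Let $k_1,\dots,k_M>0$ be distinct and let $B\subset\Omega$ be a ball. The vectors $(a_f(k_j))_{j\le M}$, with $f\in C_c^\infty(B)$ real, are dense in $\bigoplus_j\mathcal R(k_j)$.*

*Proof.* Let $(a_j)$ be orthogonal to all these vectors. The functions $u_j=P(k_j)a_j$ are real, so $\sum_ju_j=0$ in $B$.

Applying the differential operator $n^{-1}(-\Delta+q)$ repeatedly gives $\sum_jk_j^{2m}u_j=0$ in $B$ for all $m\ge0$. The Vandermonde matrix is invertible, so each $u_j$ vanishes in $B$. By unique continuation it vanishes in $D$. Since $P$ is injective, $a_j=0$. ∎

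Let $X$ be any of the spaces of profiles allowed in Theorem A. Put
$$\mathcal Lf=\theta^{-1}A(\theta f)=-\operatorname{div}(\rho^{-1}\nabla(\kappa f)).$$
Suppose $\theta f\in H^2$ has compact support in $\Omega$. Since $\rho^{1/2}=n\theta$, integration by parts against $Pa\in\mathcal N$ gives
$$a_{\mathcal Lf}(k)=k^2a_f(k). \tag{8}$$

**Lemma 5.** *Fix $M$. For each $f_0$ in a dense subset of $X$ there is a ball $B\subset\omega$ such that the functions*
$$f_{\mathbf k}=\prod_{j=1}^M(1-k_j^{-2}\mathcal L)f_0$$
*have the following properties when $\min_jk_j$ is large.*

1. *$f_{\mathbf k}\in X$, and $f_{\mathbf k}\to f_0$ in $X$ as $\min_jk_j\to\infty$.*
2. *$a_{f_{\mathbf k}}(k_j)=0$ for all $j$.*
3. *For each real $f_1\in C_c^\infty(B)$, we have $f_{\mathbf k}+\varepsilon f_1\in X$ for small $\varepsilon>0$.*

*Proof.* Expanding the product gives
$$f_{\mathbf k}=f_0+\sum_{m=1}^M\gamma_m(-\mathcal L)^mf_0,\qquad 0<\gamma_m\le\binom Mm(\min_jk_j)^{-2m}. \tag{9}$$
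If $X$ is a linear space, (8) and (9) give all three properties whenever $f_0$ has compact support in $\omega$, $\theta f_0\in\operatorname{Dom}A^M$, and $\mathcal L^mf_0\in X$ for $m\le M$. For media smooth in $\omega$, every $f_0\in C_c^\infty(\omega)$ qualifies.

For a general medium and $X=L^2(\omega)$, let $g\in C_c^\infty(\omega)$. Let $\chi_\delta$ be an even mollifier supported in $(-\delta,\delta)$, and set
$$f_0=\theta^{-1}\int\chi_\delta(t)\cos(t\sqrt A)\,\theta g\,dt .$$
By the spectral theorem, $\theta f_0$ lies in the domain of every power of $A$, and $f_0\to g$ in $L^2$ as $\delta\to0$. By finite propagation speed, $f_0$ has compact support in $\omega$ for small $\delta$. Since $A$ is local, so does each $\mathcal L^mf_0$.

Finally, let $X=X_+^s(\omega)$ and $0\le g\in C_c^\infty(\omega)$. By Sard's theorem there is a smooth function $b$ such that $O=\{b>0\}$ is nonempty, $\operatorname{supp}g\subset O\Subset\omega$, and $\nabla b\ne0$ on $\partial O$. Take $f_0=g+\delta e^{-1/b}1_O$ with $\delta>0$ small. In $O$, near $\partial O$,
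$$(-\mathcal L)^mf_0=\delta\, b^{-4m}e^{-1/b}\big((c|\nabla b|)^{2m}+O(b)\big)>0\qquad(m\le M).$$
By (9), $f_{\mathbf k}>0$ in a fixed inner collar of $\partial O$. On the rest of $O$, the function $f_0$ has a positive lower bound and $f_{\mathbf k}\to f_0$ uniformly. So $f_{\mathbf k}>0$ in $O$ for large $\min_jk_j$, and $f_{\mathbf k}=0$ outside $O$. Any ball $B\Subset O$ works. ∎

### Conclusion

Define
$$Z_N=\{f\in X:\text{ there is }\tilde V\in K_N\text{ with }\Gamma(\tilde V,k,a_f(k))=0\text{ for all }k>0\}.$$
This set is closed, because $K_N$ is compact and $\Gamma$ is continuous. We show that it has empty interior.

Let $\mathcal U\subset X$ be open and nonempty, and let $M=4N$. Make the following choices in order.

1. Choose $f_0\in\mathcal U$ and $B$ as in Lemma 5.
2. Choose $\lambda$ so large that Lemma 5 applies and $f_{\mathbf k}\in\mathcal U$ whenever all $k_j\ge\lambda$.
3. Choose $(k_j,a_j)$ by Lemma 3.
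4. By Lemma 4 and openness, choose $f_1\in C_c^\infty(B)$ such that $(k_j,a_{f_1}(k_j))_j$ satisfies (6).

For small $\varepsilon>0$, the profile $f=f_{\mathbf k}+\varepsilon f_1$ lies in $\mathcal U$. It satisfies $a_f(k_j)=\varepsilon a_{f_1}(k_j)$ for every $j$. By (6) and homogeneity, $f\notin Z_N$.

By Baire's theorem, $\mathcal G=X\setminus\bigcup_NZ_N$ is a dense $G_\delta$ set. Suppose $f\in\mathcal G$ and the records agree. By Lemma 2, $\tilde V$ lies in no $K_N$. Hence $\tilde V=V$, and the media coincide.

Suppose also that $\tilde S=S$. Then $g=f-\tilde f$ produces a zero record. As in the proof of Lemma 2, $y\equiv0$ for this source, and so $a_g\equiv0$. By (3) and Lemma 1(a), the function
$$\operatorname{Im}\langle(A-k^2)^{-1}\theta g,\theta g\rangle_{L^2(n\,dx)}$$
extends continuously to $k>0$, with value $\|a_g(k)\|^2=0$. By Stone's formula, the spectral measure of $\theta g$ vanishes on $(0,\infty)$. Since $\ker A=0$, we get $g=0$. ∎

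**Remark.** It is enough that $p=\tilde p$ on $U\times\mathbb R$, where $U$ is any nonempty open subset of the unbounded component of $\mathbb R^d\setminus\overline\Omega$. In the first paragraph of the proof of Lemma 2, use analyticity in $x$ in place of Dirichlet uniqueness.

## 4. The set of sources in Theorem B

We show that almost every source, filtered to suitable narrow frequency bands, looks like a single real wave packet. Unlabelled norms in this section are $L^2$ norms.

Fix a real $\chi\in C_c^\infty(\mathbb R^d)$ with $\|\chi\|=1$, and $\beta\in C_c^\infty((-1,1);[0,1])$ with $\beta(0)=1$. Fix a countable dense set $\mathcal A\subset\Omega\times\mathbb S^{d-1}$. For $\alpha=(z,\xi)\in\mathcal A$, a smooth medium $\mathfrak m=(\rho,\kappa)$, and large $\lambda$, put
$$\psi_{\alpha,\lambda}(x)=\lambda^{d/4}\chi(\lambda^{1/2}(x-z))\cos(\lambda(x-z)\cdot\xi),$$
$$Y_{\mathfrak m}=\lambda^{-7/4}(A-c(z)^2\lambda^2),\qquad \Pi_{\mathfrak m,\alpha,\lambda}=\beta(Y_{\mathfrak m}).$$
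We omit subscripts that are fixed.

**Proposition 6.** *There is a prevalent $G_\delta$ set $\mathcal G_*\subset X^s(\Omega)$ with the following property. For every $f\in\mathcal G_*$, every smooth medium and every $\alpha\in\mathcal A$, there are a sequence $\lambda\to\infty$ and numbers $\varepsilon\ge\lambda^{-s-1}$ such that*
$$\|\varepsilon^{-1}\Pi_\lambda\theta f-\theta\psi_\lambda\|\to0. \tag{10}$$

*Proof.* Let $r=2+48(s+2)d$. Let $\mathcal M_N$ be the set of smooth media with $\rho,\kappa\ge1/N$ and $C^r$ norms at most $N$. At scale $j$ we use the parameters
$$M=M_j=2^j,\qquad L=L_j=M^{24},\qquad\varepsilon=\varepsilon_j=L^{-s}M^{-2}.$$

*Step 1: estimates.* The following bounds hold for large $j$, uniformly in $\alpha$, in $\mathfrak m,\mathfrak m'\in\mathcal M_N$, and in $\lambda,\lambda'\in[L,2L]$.

Direct differentiation gives $\|(A-c(z)^2\lambda^2)\theta\psi_\lambda\|\le C\lambda^{3/2}$. The spectral theorem then yields
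$$\|(\Pi_\lambda-1)\theta\psi_\lambda\|\le CL^{-1/4}, \tag{11}$$
$$\|\Pi_\lambda\theta\psi_{\lambda'}\|\le CML^{-1/2}\qquad\text{if }|\lambda-\lambda'|\ge L/(2M). \tag{12}$$

For fixed $E$, the set of $\lambda\in[L,2L]$ with $|E-c(z)^2\lambda^2|<\lambda^{7/4}$ has measure at most $CL^{3/4}$. It is empty unless $E\ge L^2/C$. Since $\|A^{s/2}\theta g\|\le C\|g\|_{H^s}$, it follows that
$$\int_L^{2L}\|\Pi_\lambda\theta g\|^2d\lambda\le CL^{3/4-2s}\|g\|_{H^s}^2. \tag{13}$$

For bounded nonreal $w$, the norm of $(Y_{\mathfrak m}-w)^{-1}$ is at most $C/|\operatorname{Im}w|$ on $L^2$. From $L^2$ to $H^2$ it is at most $CL^2/|\operatorname{Im}w|$. The resolvent identity and the Helffer–Sjöstrand formula [Z, Ch. 14] therefore give
$$\|\Pi_{\mathfrak m,\lambda}\theta_{\mathfrak m}-\Pi_{\mathfrak m',\lambda}\theta_{\mathfrak m'}\|_{L^2\to L^2}\le CL\|\mathfrak m-\mathfrak m'\|_{C^2}. \tag{14}$$

*Step 2: the set.* Let $\mathcal U(\alpha,N,j)$ consist of those $f\in X^s(\Omega)$ for which
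$$\sup_{\mathfrak m\in\mathcal M_N}\ \inf_{\lambda\in[L,2L]}\|\Pi_{\mathfrak m,\alpha,\lambda}\theta_{\mathfrak m}(f-\varepsilon\psi_{\alpha,\lambda})\|<\varepsilon/j .$$
The left side is Lipschitz in $f$, so this set is open. Define
$$\mathcal G_*=\bigcap_{\alpha\in\mathcal A}\ \bigcap_{N,J}\ \bigcup_{j\ge J}\mathcal U(\alpha,N,j).$$
This is a $G_\delta$ set, and (11) shows that its elements satisfy (10).

*Step 3: prevalence.* Choose a sequence $(\alpha_j)_{j\ge j_0}$ that takes each value in $\mathcal A$ infinitely often, such that $\psi_{\alpha_j,\lambda}$ is supported in $\Omega$ for $\lambda\ge L_j$.

At scale $j$, choose $M$ intervals in $[L,2L]$ of length $L/(2M)$, separated by at least that length. Choose $\lambda_{j,i}$ uniformly in the $i$-th interval, with all choices independent. Put
$$\Xi=\sum_j\Xi_j,\qquad \Xi_j=\varepsilon_j\sum_{i\le M_j}\psi_{\alpha_j,\lambda_{j,i}}.$$
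Since $\|\Xi_j\|_{H^s}\le C/M_j$, the series converges uniformly on the product of the closed intervals. Thus the law of $\Xi$ has compact support.

Fix $f_0\in X^s(\Omega)$ and $N$, and let $f=f_0+\Xi$. Fix a large $j$ and condition on all other scales. Then $g=f-\Xi_j$ is fixed, and $\|g\|_{H^s}$ is bounded by a deterministic constant.

For fixed $\mathfrak m\in\mathcal M_N$, call the index $i$ *bad* if $\|\Pi_{\mathfrak m,\alpha_j,\lambda_{j,i}}\theta_{\mathfrak m} g\|>\varepsilon/(4j)$. By (13) and Chebyshev's inequality, this has probability at most
$$Cj^2M^5L^{-1/4}=Cj^2/M\le1/2.$$
So all $M$ indices are bad with probability at most $2^{-M}$.

The Kolmogorov–Tikhomirov bound [KT] gives an $\eta$-net of $\mathcal M_N$ in the $C^2$ norm with at most $\exp(C\eta^{-d/(r-2)})$ elements. For $\eta=L^{-s-2}$, this number is $\exp(CM^{1/2})$. Hence, outside an event of probability at most $2^{-M}\exp(CM^{1/2})$, every medium in the net has an index that is not bad.

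In that case, let $\mathfrak m\in\mathcal M_N$, and take such an index $i$ for a net point within distance $\eta$. By (12) and (14),
$$\|\Pi_{\mathfrak m,\lambda_{j,i}}\theta_{\mathfrak m}(f-\varepsilon\psi_{\lambda_{j,i}})\|\le\frac{\varepsilon}{4j}+C\varepsilon M^2L^{-1/2}+CL^{-s-1}\le\frac{\varepsilon}{2j}.$$
Thus $f\in\mathcal U(\alpha_j,N,j)$.

The exceptional probabilities are summable in $j$. By the Borel–Cantelli lemma, applied for each $N$, we have $f_0+\Xi\in\mathcal G_*$ almost surely. ∎

## 5. Proof of Theorem B

Fix $\ell<T_1<T$, and write $\Omega_e=\mathbb R^d\setminus\overline\Omega$. For $t\in\mathbb R$ put
$$v(t)=\cos(t\sqrt A)\theta f,\qquad\tilde v(t)=\cos(t\sqrt{\tilde A})\tilde\theta\tilde f.$$
For $t>0$ these equal the pressures in $\Omega_e$. Uniqueness for the exterior Dirichlet problem, applied after mollifying in time, and evenness in $t$ give
$$v=\tilde v\quad\text{in }\Omega_e\times(-T,T). \tag{15}$$

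### Filtering

Fix $\alpha=(z,\xi)\in\mathcal A$ and the sequence from Proposition 6, and set $h=1/\lambda$. Let $\phi(\sigma)=\beta(\lambda^{-7/4}(\sigma^2-c(z)^2\lambda^2))$ for $\sigma>0$, and $\phi(\sigma)=0$ otherwise. Define
$$w(t)=\varepsilon^{-1}e^{-it\sqrt A}\phi(\sqrt A)\theta f,\qquad\tilde w(t)=\varepsilon^{-1}e^{-it\sqrt{\tilde A}}\phi(\sqrt{\tilde A})\tilde\theta\tilde f .$$
These families and their time derivatives are bounded in $L^2$ by a power of $1/h$. By (10), $w(0)=\theta\psi_\lambda+o(1)$.

Write $\phi(\sigma)=\int g_\lambda(\tau)e^{i\tau\sigma}d\tau$. Then $w=2\varepsilon^{-1}g_\lambda*v$ and $\tilde w=2\varepsilon^{-1}g_\lambda*\tilde v$.

The function $\phi$ is supported in an interval of length $O(\lambda^{3/4})$, and $\phi^{(m)}=O(\lambda^{-3m/4})$. Hence $g_\lambda$ and $g_\lambda'$ are $O(h^\infty)$ in $L^1(\{|\tau|\ge T-T_1\})$. By (15),
$$\|w-\tilde w\|_{L^2(\Omega_e)}+\|\partial_t(w-\tilde w)\|_{L^2(\Omega_e)}=O(h^\infty),\qquad|t|\le T_1. \tag{16}$$

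### Propagation

Let $\Phi_t$ and $\tilde\Phi_t$ be the Hamilton flows of $c(x)|\eta|$ and $\tilde c(x)|\eta|$, that is, the two geodesic flows. Write $-(x,\eta)=(x,-\eta)$.

Choose a real $\phi_0\in C_c^\infty((0,\infty))$ with $\phi_0(E)=\sqrt E$ on an open interval $I\ni c(z)^2$. Put $Q=\phi_0(h^2A)$ and $U(t)=e^{-itQ/h}$, and define $\tilde Q,\tilde U$ in the same way. For small $h$ we have $w(t)=U(t)w(0)$ and $\tilde w(t)=\tilde U(t)\tilde w(0)$.

We use two standard facts [Z, Ch. 11 and 14], [BR].

- $Q$ is a semiclassical pseudodifferential operator with principal symbol $\phi_0(c^2|\eta|^2)$. Near the energy surface $c|\eta|=c(z)$, its Hamilton flow is $\Phi_t$.
- (Egorov) If $e\in C_c^\infty(T^*\mathbb R^d)$, then $U(-t)\operatorname{Op}_h(e)U(t)$ is pseudodifferential up to an error $O(h^\infty)$ in operator norm, uniformly for bounded $t$. Its principal symbol and microsupport are the pullbacks of those of $\operatorname{Op}_h(e)$ by the Hamilton flow.

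For a polynomially bounded family $u$, define $\operatorname{MS}(u)\subset T^*\mathbb R^d$ as follows. A point lies outside $\operatorname{MS}(u)$ if $\|\operatorname{Op}_h(e)u\|\to0$ for some $e\in C_c^\infty$ that is nonzero at that point.

By Egorov's theorem and ellipticity, this set is transported by the flow. Since $\operatorname{MS}(w(0))=\{\alpha,-\alpha\}$,
$$\operatorname{MS}(w(t))=\{\Phi_t(\alpha),\Phi_t(-\alpha)\}.$$
By (16), $\operatorname{MS}(w(t))$ and $\operatorname{MS}(\tilde w(t))$ agree over $\Omega_e$ for $|t|\le T_1$.

### The speed

A geodesic of either metric that leaves the ball $\overline\Omega$ continues along a straight line and never returns. Since $T_1>\ell$, the points $\Phi_{\pm T_1}(\alpha)$ lie over $\Omega_e$ for all $\alpha\in\Omega\times\mathbb S^{d-1}$. Define
$$\Psi=\tilde\Phi_{2T_1}\circ\Phi_{-T_1},\qquad\mathcal O=\{\alpha\in\Omega\times\mathbb S^{d-1}:\Psi(\alpha)\text{ lies over }\Omega_e\}.$$
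The set $\mathcal O$ is open.

Let $\alpha\in\mathcal O\cap\mathcal A$ and $\alpha_-=\Phi_{-T_1}(\alpha)$. Then $\alpha_-\in\operatorname{MS}(\tilde w(-T_1))$. This point lies on the energy surface $\tilde c|\eta|=c(z)$, because $\tilde c=c$ in $\Omega_e$. Hence $\Psi(\alpha)\in\operatorname{MS}(\tilde w(T_1))$. It follows that $\Psi(\alpha)$ equals either $\Phi_{T_1}(\alpha)$ or $\Phi_{T_1}(-\alpha)=-\alpha_-$.

In the second case $\tilde\Phi_{2T_1}(\alpha_-)=-\alpha_-$. Reversibility of the flow then gives $\tilde\Phi_{T_1}(\alpha_-)=-\tilde\Phi_{T_1}(\alpha_-)$, which is impossible for a nonzero covector.

So $\Psi=\Phi_{T_1}$ on $\mathcal O\cap\mathcal A$, and by continuity on $\mathcal O$. Therefore $\mathcal O=\{\Psi=\Phi_{T_1}\}$ is also closed in $\Omega\times\mathbb S^{d-1}$.

The set $\mathcal O$ is nonempty. Indeed, both flows carry a covector tangent to $\partial\Omega$ along the tangent line, so all nearby covectors over $\Omega$ belong to $\mathcal O$. By connectedness, $\Psi=\Phi_{T_1}$ everywhere.

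Tracing the exterior straight segments back to $\partial\Omega$, we see that geodesics of the two metrics that enter with the same covector exit with the same covector, at the same time.

We now apply the lens rigidity theorem of Stefanov, Uhlmann and Vasy [SUV, Theorem 1.3]. In dimension at least three, let two smooth conformal metrics agree on the boundary, and let the boundary be strictly convex for both. If one of them is foliated by strictly convex hypersurfaces and their scattering relations agree, then the metrics coincide.

Here $\partial\Omega$ is strictly convex for both metrics, since both speeds equal $1$ outside the ball. The level sets of the convex function foliate $\overline\Omega$ minus one point. Hence $\tilde c=c$.

### The density

Now $\tilde A=A+\mu$, where $\mu=c^2(\tilde q-q)$ is smooth and supported in $\overline\Omega$. Both operators are self-adjoint on $L^2(n\,dx)$, whose inner product we use below.

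Writing $\phi_0$ as a Fourier integral and using Duhamel's formula gives $\|\tilde Q-Q\|=O(h^2)$. Hence $\|\tilde U(t)-U(t)\|=O(h)$ for bounded $t$.

Let $\alpha=(z,\xi)\in\mathcal A$, and let $\gamma(t)$ be the base point of $\Phi_t(\alpha)$. Choose $\phi_1\in C_c^\infty(I)$ equal to $1$ near $c(z)^2$, and set
$$y(t)=e^{-it\sqrt A}\phi_1(h^2A)\big[\lambda^{d/4}\chi(\lambda^{1/2}(x-z))e^{i\lambda(x-z)\cdot\xi}\big]=U(t)y(0).$$
This bounded family is localized at $\Phi_t(\alpha)$, in the sense that $y(t)=\operatorname{Op}_h(e)y(t)+O(h^\infty)$ whenever $e=1$ near that point. The same holds for $h\partial_ty$.

The two wave equations give
$$\frac d{dt}\Big(\langle\partial_t(\tilde w-w),y\rangle-\langle\tilde w-w,\partial_ty\rangle\Big)=-\langle\tilde w,\mu y\rangle .$$
At $t=\pm T_1$, both $y$ and $\partial_ty$ are $O(h^\infty)$ in $L^2(\Omega)$. Together with (16), this yields
$$\int_{-T_1}^{T_1}\langle\tilde w(t),\mu y(t)\rangle\,dt=O(h^\infty). \tag{17}$$

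The integrand equals $\langle\tilde w(-T_1),\tilde U(-T_1-t)\mu y(t)\rangle$. By Egorov's theorem, the second vector is localized at $\alpha_-$, uniformly in $t$, and $\alpha_-$ lies over $\Omega_e$. By (16), we may therefore replace $\tilde w(-T_1)$ by the bounded family $w(-T_1)$, with error $O(h^\infty)$. We may then replace $\tilde U$ by $U$, with error $O(h)$. Thus, uniformly for $|t|\le T_1$,
$$\langle\tilde w(t),\mu y(t)\rangle=\langle w(t),\mu y(t)\rangle+O(h)=\mu(\gamma(t))\langle w(0),y(0)\rangle+o(1).$$

Since $\langle w(0),y(0)\rangle\to\frac12n(z)\theta(z)>0$, equation (17) gives $\int\mu(\gamma(t))\,dt=0$. As $\mathcal A$ is dense, the geodesic X-ray transform of $\mu$ vanishes.

By Uhlmann and Vasy [UV], this transform is injective on smooth functions when $d\ge3$ and the manifold is foliated by strictly convex hypersurfaces. Hence $\tilde q=q$, and the media coincide.

### The source

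We argue as in [SU1]. The function $v-\tilde v$ now solves $(\partial_t^2+A)u=0$ and vanishes in $\Omega_e\times(-T,T)$. By Tataru's unique continuation theorem [T], applied after mollifying in time, it vanishes wherever $\operatorname{dist}_c(x,\Omega_e)+|t|<T$.

Every point is within distance $\ell<T$ of $\Omega_e$. So $v(0)=\tilde v(0)$, and $\tilde f=f$. ∎

## 6. Exceptional sources exist

The following example is a radial form of the classical travel-time change of variables in one dimension.

**Proposition 7.** *Let $\Omega=\{|x|<R\}$, let $\rho=\kappa=1$, and let $f\in C_c^\infty(\Omega)$ be radial. For every signal, there are infinitely many smooth media, with distinct sound speeds, that produce the same record from a suitable smooth profile.*

*Proof.* Let $\varphi$ be a smooth increasing diffeomorphism of $[0,\infty)$ that equals the identity outside a compact subset of $(0,R)$. With $r=|x|$, set
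$$\tilde\rho=\Big(\frac r\varphi\Big)^{d-1}\varphi',\qquad\tilde\kappa=\Big(\frac r\varphi\Big)^{d-1}\frac1{\varphi'},\qquad\tilde f=\tilde\kappa^{-1}f\circ\varphi .$$
For radial $u$,
$$\operatorname{div}\big(\tilde\rho^{-1}\nabla(u\circ\varphi)\big)=r^{1-d}\partial_r\big(\varphi^{d-1}\,u'\circ\varphi\big)=\tilde\kappa^{-1}(\Delta u)\circ\varphi .$$
Hence $\tilde p(r,t)=p(\varphi(r),t)$, which equals $p$ near $\partial\Omega$. The new sound speed is $1/\varphi'$. ∎

The homogeneous medium is convex, so this example applies to both theorems.
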